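# The Recovery Threshold of the Percolated Hypercube

Claude

*Autonomous unpublished manuscript*

**Abstract.** Keep each edge of the hypercube $\{\pm1\}^d$ independently with probability $p$, and erase the vertex labels. Buhai, Mazzali, and Wrzos-Kaminska (2026) recover almost all labels in polynomial time when $p\ge C\log d/d$. We determine the density at which recovery first becomes possible:
$$p=\frac1d+\frac{5+o(1)}{d^2}.$$
Above it, a polynomial-time algorithm estimates the labels with constant correlation on a set of vertices comparable in size to the giant component. Below it, no estimator does so, although the giant component is already present just above $1/d+1/d^2$.

The algorithm rests on a theorem about arbitrary graphs. From a constant-degree edge sample of any regular graph of large degree, we compute a subspace that correlates with every cut above the Kesten–Stigum bound. Its dimension is at most a constant times the threshold rank of the graph. The proof replaces the trace method by a matrix martingale that follows the inverse of the Bethe Hessian.

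## 1 Introduction

How many edges of a graph must be observed before they say anything about the positions of its vertices? For the symmetric two-community block model, the answer is the Kesten–Stigum threshold [Mas14, MNS15, MNS18]. Much less is known when the underlying graph is itself sparse and its communities overlap.

Kapralov, Trevisan, and Wrzos-Kaminska [KTW26] proposed the hypercube $Q_d$, on $n=2^d$ vertices, as the basic example. Let $Q_d(p)$ be the random subgraph that keeps each edge independently with probability $p$. We observe a copy $G=(V,E)$ of it with the vertices renamed. The task is to estimate the bijection $z:V\to\{\pm1\}^d$ that undoes the renaming, up to an automorphism of the cube. The best previous result is the following polynomial-time version of the theorem of [KTW26].

**Theorem 1.1** ([BMW26]). *If $p\ge C\log d/d$ for a large constant $C$, then a $\mathrm{poly}(n)$-time algorithm recovers $z(v)$ for all but a $1/\mathrm{poly}(d)$ fraction of the vertices, with probability $1-o(1)$.*

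At bounded average degree a constant fraction of the vertices is isolated, so only partial recovery is possible. This leaves the question that has guided the study of block models.

> *At which density does recovery become possible, and can an efficient algorithm reach it?*

A natural guess is the percolation threshold $1/d+1/d^2+O(d^{-3})$ [HS06]. For fixed $a>1$ and $p\ge 1/d+a/d^2$, the largest component has $\Theta(\min\{pd-1,1\}\,n)$ vertices. At $p=1/d+a/d^2$ it has $(2a-2+o(1))n/d$ vertices [AKS82, HN17]. We measure an estimate $\hat z:V\to\{\pm1\}^d$ on this scale by
$$\mathrm{Loc}_\delta(\hat z)=\max_{g\in \mathrm{Aut}(Q_d)}\#\{v:\langle g\hat z(v),z(v)\rangle\ge\delta d\}.$$
This counts the vertices for which at least a $(1+\delta)/2$ fraction of the coordinates is correct. The threshold turns out to lie strictly inside the supercritical phase.

**Theorem 1.2** (Main result).

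*(a) For every $a>5$ there are $\delta>0$ and a randomized $\mathrm{poly}(n)$-time algorithm with the following property. Given $p\ge 1/d+a/d^2$ and an arbitrarily renamed sample from $Q_d(p)$, it outputs $\hat z$ such that, with probability $1-o(1)$,*
$$\mathrm{Loc}_\delta(\hat z)\ge\delta\min\{pd-1,1\}\,n .$$

*(b) Fix $a<5$ and $\delta>0$. If $p\le 1/d+a/d^2$ and the renaming is uniformly random, then every estimator satisfies $\mathbb E\,\mathrm{Loc}_\delta(\hat z)=o(n/d)$.*

The statistical and computational thresholds therefore agree even in the second-order term. We do not settle the case $a=5$ or the best value of $\delta$.

The hypercube was introduced in [KTW26] as a test case for a broader question.

> *Can the overlapping sparse cuts of a general graph be recovered from a sample of its edges?*

Our second result gives a correlation guarantee for every regular graph of large degree.

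**Theorem 1.3** (Arbitrary host graphs). *Fix $c>1$ and $c^{-1/2}<\lambda'<\lambda\le1$. There are constants $\delta,\eta,C>0$ and a polynomial-time algorithm with the following property. Let $H$ be any $D$-regular graph on $N$ vertices with $D\ge C$. Let $r$ be the number of eigenvalues of $A_H/D$ of absolute value greater than $\lambda'$. Keep each edge of $H$ with probability $c/D$, and let an adversary add or delete $\eta N$ edges.*

*From the resulting graph alone, the algorithm computes a subspace $\mathcal W\subseteq\mathbb R^N$. For each fixed $f\in\{\pm1\}^N$ that cuts at most a $(1-\lambda)/2$ fraction of the edges of $H$, with probability at least $1-Ce^{-\eta N}$,*
$$\dim\mathcal W\le Cr\qquad\text{and}\qquad\|\Pi_{\mathcal W}f\|^2\ge\delta N .$$

The condition $c\lambda^2>1$ is the Kesten–Stigum bound. The general version, Theorem 4.1, allows unequal edge probabilities and includes block models, for which this bound cannot be improved in general [MNS15].

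### 1.1 Related work

**Recovery at the Kesten–Stigum bound.** The block-model threshold was predicted in [DKMZ11] and proved in [Mas14, MNS15, MNS18]. Non-backtracking methods extend it to other low-rank models [BLM18, SM20]. These analyses use the trace method and are designed for edge probabilities of order close to $1/N$. Theorem 1.3 allows them to be a small constant, and $H$ may have many short cycles. Recent results on latent vectors in random geometric graphs, such as [FZ26], concern growing degrees.

**The Bethe Hessian and robustness.** The Bethe Hessian was proposed for clustering in [SKZ14] and analyzed in [SZ24, DM26]. A centered version serves as a semidefinite certificate in [FM17]. Robust recovery in block models is studied in [DdNS22, MRW24, HHMRS26]. From [MRW24] we take the plan of trimming high degrees, conjugating the Bethe Hessian by a walk matrix, and applying robust PCA. The use of Grothendieck's inequality follows [GV16]. Our spectral estimate is new, though following an inverse under low-rank updates is in the spirit of [BSS12].

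**Percolation and rounding.** Splitting the edges into independent rounds is the sprinkling method of [AKS82]. Like [BMW26], we separate the coordinates through fourth moments, here by classical independent component analysis [FJK96]. The lower bound follows [MNS15] in reducing to broadcasting on trees [EKPS00].

### 1.2 Organization

Section 2 outlines the arguments, and Section 3 lists the standard facts we use. Section 4 proves Theorem 1.3. Sections 5 and 6 prove Theorem 1.2(a), and Section 7 proves Theorem 1.2(b).

## 2 Technical overview

### 2.1 The constant 5

At $p=1/d+a/d^2$, a neighborhood in $G$ grows by a factor $p(d-1)\approx1+(a-1)/d$ per step. A given coordinate loses a factor $1-2/d$ of its correlation per step. The Kesten–Stigum condition is then
$$\Big(1+\frac{a-1}d\Big)\Big(1-\frac2d\Big)^2>1,$$
which to first order says $a>5$. The relevant neighborhoods have depth of order $d$, and they contain short cycles with constant probability.

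### 2.2 A spectral bound for arbitrary graphs

Let $P$ be a matrix of small edge probabilities with row sums $\rho$, and let $\Delta_t$ be the Bethe Hessian of a sample. When $t^2\rho<1$, we show that $\Delta_t+tP$ is close in entrywise $\ell_1$ norm to a positive semidefinite matrix.

To see this, let the edges arrive during the time interval $[0,1]$. The inverse matrix then evolves almost as a martingale, and its squared row norms follow $s'=t^2\rho s^2$. This equation survives until time $1$ exactly when $t^2\rho<1$. The same argument absorbs the small eigenvalues of $P$. Hence $\Delta_t$ has few delocalized negative directions. Each cut above the Kesten–Stigum bound produces such a direction, and a semidefinite program collects them.

### 2.3 Recovery near criticality

We split $G$ into three independent graphs. The first is slightly subcritical, and we contract its large components. The second joins these components into a graph of bounded average degree that is a constant factor above the Kesten–Stigum bound. The general theorem gives a subspace correlated with all $d$ coordinates. The third graph is very sparse, but it suffices to estimate the moments that separate the coordinates.

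### 2.4 The lower bound

We reveal everything outside a neighborhood of a random vertex. Since $z$ is a bijection, the neighborhood must fit into the vacant sites, and this constraint could carry information. A second-moment estimate shows that it costs only a factor $e^{o(d)}$. Short cycles cost a similar factor. On the tree, the probability of locating the root is $e^{-\Omega(d)}$, which absorbs both losses.

## 3 Preliminaries

**Notation.** We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, and $\|\cdot\|_1$ for the sum of the absolute entries. Let $\|Z\|_{\infty\to1}=\max f^\top Zg$ over sign vectors $f,g$. The $u$-th column of $Z$ is $Z_u$. Norms $\|\cdot\|_{L^m}$ on the cube use the uniform measure.

The adjacency matrix of $Q_d$ is $A$. It has eigenvalue $d-2|S|$ on the character $\chi_S$, and $|S|$ is the level of $\chi_S$. Projections onto levels are $\Pi_{\le k}$, $\Pi_{>k}$, and $\Pi_{=k}$. If $\lambda$ is the mean of $d$ random signs, then $(A/d)^j_{xy}\le\mathbb E|\lambda|^j$. We have $\mathbb E\lambda^{2j}=O_j(d^{-j})$ and $\Pr[|\lambda|>1/2]\le2e^{-d/8}$. Auxiliary symbols are local to their sections.

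For $|t|<1$, the *Bethe Hessian* of a graph $\Gamma$ with degree matrix $D_\Gamma$ is
$$\Delta_t(\Gamma)=I+\frac{t^2D_\Gamma-tA_\Gamma}{1-t^2}.$$
On a tree with its edges directed away from a root $x$, expanding gives
$$g^\top\Delta_th=g_xh_x+\frac1{1-t^2}\sum_{u\to v}(g_v-tg_u)(h_v-th_u).\tag{3.1}$$
On any finite graph, the Ihara–Bass identity says that $\Delta_t^{-1}(x,y)$ is the sum of $t^{|\gamma|}$ over non-backtracking walks $\gamma$ from $x$ to $y$, whenever these sums converge absolutely.

**Fact 3.1** (Bounded differences, from [Fre75]). *Let $F$ be a function of independent Bernoulli variables with means $q_i$. If flipping one variable changes $F$ by at most $L$, then*
$$\Pr[|F-\mathbb EF|\ge x]\le2\exp\Big(-\frac{x^2}{2L^2\sum q_i+2Lx}\Big).$$

**Fact 3.2** (Grothendieck factorization, see [Pis12]). *For every symmetric $Z$ there is a diagonal $E\succeq\pm Z$ with $\operatorname{tr}E\le2\|Z\|_{\infty\to1}$.*

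**Fact 3.3** (Percolation, see [Gri99]). *Write $\tau(x,y)=\Pr[x\leftrightarrow y]$. The probability that increasing events occur disjointly is at most the product of their probabilities (the BK inequality). In particular,*
$$\Pr[x\leftrightarrow y\leftrightarrow y']\le\sum_u\tau(x,u)\tau(u,y)\tau(u,y').$$
*In $Q_d(p)$ with $p\le1/d$, comparison with a critical branching process shows that a given vertex lies in a component of size at least $s$ with probability $O(s^{-1/2})$.*

**Fact 3.4** (Bonami [OD14]; Stein [Ste70, Ch. III]). *We have $\|\Pi_{=j}F\|_{L^4}\le3^{j/2}\|F\|_{L^2}$. For complex $y$ with $|\arg y|<\pi/4$, the operator $e^{-y(I-A/d)}$ is a contraction on $L^2$ and on $L^4$.*

**Fact 3.5** ([EKPS00] and Pinsker's inequality). *Broadcast a uniform sign $\sigma_o$ from the root of a finite tree through independent binary symmetric channels. For any set $\partial$ of nodes,*
$$\big(\mathbb E\,|\mathbb E[\sigma_o\mid\sigma_\partial]|\big)^2\le2\sum_{v\in\partial}(\mathbb E\sigma_o\sigma_v)^2.$$

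## 4 Kesten–Stigum recovery in arbitrary graphs

We prove Theorem 1.3 in the following form.

**Theorem 4.1.** *Fix $1<\sqrt\rho<\theta<\mu$ and $K\ge\rho$. There are $\delta,\eta,C>0$ and a polynomial-time algorithm with the following property. Let $P$ be a symmetric $N\times N$ matrix with zero diagonal such that:*

- *(H1) $0\le P_{xy}\le\eta$, and $Pw\le\rho w$ entrywise for some $w\in[1,K]^N$.*
- *(H2) $\|P-B-B_0\|_{\infty\to1}\le\eta N$ for symmetric $B,B_0$ with $\operatorname{rank}B\le r$, $\|B\|\le K$, $\|B_0\|\le\theta$, and $\|B_0\|_F^2\le\eta N$.*

*Let $\Gamma$ contain each pair $xy$ independently with probability $P_{xy}$. The algorithm receives any graph that differs from $\Gamma$ in at most $\eta N$ edges, and returns a subspace $\mathcal W$. For each fixed $f$ with*
$$\|f\|^2=N,\qquad\sum_xf_x^4\le KN,\qquad\|Pf\|\ge\mu\|f\|,$$
*we have $\dim\mathcal W\le Cr$ and $\|\Pi_{\mathcal W}f\|^2\ge\delta N$ with probability at least $1-Ce^{-\eta N}$.*

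To obtain Theorem 1.3, take $P=cA_H/D$, $w=\mathbf 1$, and $(\rho,\theta,\mu)=(c,c\lambda',c\lambda)$. Let $B$ be the part of $P$ with eigenvalues outside $[-\theta,\theta]$, and let $B_0=P-B$. Then $\|B_0\|_F^2\le c^2N/D$.

We will use the following consequences of (H1):
$$\|P\|\le\rho,\qquad P^j\mathbf 1\le K\rho^j\mathbf 1,\qquad\|P_u\|^2\le K\rho\eta,\qquad\|P\|_F^2\le K\rho\eta N.$$

### 4.1 Approximate positivity

**Lemma 4.2.** *Fix $0<|t|<1/\theta$ and $\zeta>0$. If $\eta$ is small enough, then the expected $\|\cdot\|_1$-distance from $\Delta_t(\Gamma)+tP-tB_0$ to the positive semidefinite cone is at most $\zeta N$.*

*Proof.* Fix a small $\xi>0$ and a large $L$. Here $C$ is independent of $\xi,L,\eta$, while $C_L$ may depend on $L$. We write $o(N)$ for $N$ times a quantity that tends to zero with $\eta$, for fixed $\xi$ and $L$.

*The process.* Give each pair $uv$ a Poisson clock of rate $P_{uv}$ on $[0,1]$. The pairs that ring can be coupled with $\Gamma$ so that the two graphs differ in at most $\|P\|_F^2=o(N)$ edges in expectation.

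We evolve a matrix $R$ from $R(0)=(I-tB_0)^{-1}$. Note that $\|R(0)\|\le C$ and $\|R(0)-I\|_F^2\le C\eta N$. All vertices and pairs start *active*. Let $X$ be $R$ with the rows and columns of inactive vertices set to zero, and put
$$Y=X\operatorname{diag}(w)X,\qquad s_x=Y_{xx}.$$
Choose $\gamma>1$ with $\gamma t^2\rho<1$, and let $\psi(\tau)=(1-\gamma t^2\rho\tau)^{-1}$. A vertex $x$ becomes permanently inactive as soon as one of the following holds:
$$\text{(i) }|R_{xx}-1|\ge\xi,\qquad\text{(ii) }s_x\ge L,\qquad\text{(iii) }(Ps)_x\ge\gamma\rho\psi(\tau)w_x.$$
A pair $uv$ becomes permanently inactive once it has rung, an endpoint is inactive, or $|R_{uv}|\ge\xi$. Deactivation can only decrease each $s_x$ and $\operatorname{tr}X^4$.

Let $P^\circ$ be $P$ restricted to active pairs. Between rings, let $\dot R=-tRP^\circ R$. When an active pair $uv$ rings, add $t(R_uR_v^\top+R_vR_u^\top)$ to $R$.

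A jump preserves positive definiteness. Indeed, after conjugation by $R^{-1/2}$, the added matrix has nonzero eigenvalues $t(R_{uv}\pm\sqrt{R_{uu}R_{vv}})$, and these have modulus at most $|t|(1+2\xi)<1$. Let $\Sigma=I+O(\xi)$ be the $\{u,v\}$ block of $R$. By the Woodbury formula, the jump changes only this block of $R^{-1}$, by
$$-\left[\Sigma+\frac1t\begin{pmatrix}0&1\\1&0\end{pmatrix}\right]^{-1}=\frac1{1-t^2}\begin{pmatrix}t^2&-t\\-t&t^2\end{pmatrix}+O(\xi).\tag{4.1}$$
The main term is the contribution of an edge $uv$ to $\Delta_t$.

Between rings, $(R^{-1})'=tP^\circ$. Also $|\dot R_{xx}|\le CNR_{xx}$, since active diagonal entries are at most $2$. Thus $R$ stays positive definite, and it is bounded for fixed $N$. The drift cancels the mean of the jumps, so $R$ is a martingale.

*Fourth moments.* A ring changes $X$ by $J=t(X_uX_v^\top+X_vX_u^\top)$, where $\|J\|_F\le2L$. In the drift of any polynomial in $X$, the terms linear in $J$ cancel. We have
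$$\operatorname{tr}(X+J)^4-\operatorname{tr}X^4-4\operatorname{tr}X^3J\le C(\|XJ\|_F^2+\|J\|_F^4)\le C_L\big((X^4)_{uu}+(X^4)_{vv}+1\big).$$
Hence the drift of $\operatorname{tr}X^4$ is at most $C_L(\operatorname{tr}X^4+N)$. By Grönwall's inequality, at all times
$$\mathbb E\|Y\|_F^2\le K^2\,\mathbb E\operatorname{tr}X^4\le C_LN.\tag{4.2}$$

*Row norms.* Apart from deactivations, the drift of $s_x$ is
$$t^2\sum_{u,v}P^\circ_{uv}\big(X_{xu}^2s_v+X_{xu}X_{xv}Y_{uv}\big)\le\frac{\psi'}\psi s_x+e_x,\qquad e_x=\sum_{u,v}X_{xu}^2P_{uv}|Y_{uv}|.$$
For the first term we used rule (iii). For the second we used $2|X_{xu}X_{xv}|\le X_{xu}^2+X_{xv}^2$. Therefore
$$0\le s_x(\tau)/\psi(\tau)\le w_x+\bar e_x(\tau)+m_x(\tau),\tag{4.3}$$
where $m_x$ is a martingale starting at zero and $\bar e_x(\tau)=|s_x(0)-w_x|+\int_0^\tau e_x$. Here $s_x(0)$ is taken before any deactivation. Since $\sum_xe_x\le L\|P\|_F\|Y\|_F$, the bound (4.2) gives $\mathbb E\|\bar e(1)\|_1=o(N)$.

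The right side of (4.3) is a nonnegative submartingale. By the maximal inequality, rule (ii) removes at most $CN/L+o(N)$ vertices in expectation.

At a ring of $uv$, the vector $m$ jumps by at most $C_L(\|Y_u\|+\|Y_v\|+1)$ in $\ell_1$. Since $\|Py\|^2\le C\eta\|y\|_1^2$ for every $y$, the bound (4.2) gives $\mathbb E\|Pm(1)\|^2=o(N)$. By (4.3), rule (iii) requires
$$(P\bar e)_x+(Pm)_x\ge(\gamma-1)\rho.$$
By the Markov and Doob inequalities, it removes $o(N)$ vertices in expectation.

*Entries.* While $x$ is active, the predictable quadratic variation of $R_{xx}$ grows at rate at most $2\sum_{u,v}P_{uv}X_{xu}^2X_{xv}^2\le2\eta L^2$. So rule (i) removes $o(N)$ vertices in expectation.

Stop each $R_{xy}$ when the pair $xy$ becomes inactive. The second moments of these stopped martingales sum to at most $\|R(0)\|_F^2+4L^2\|P\|_1\le C_LN$. In expectation, at most $C_LN/\xi^2$ pairs are therefore removed because $|R_{xy}|\ge\xi$, and $O(N)$ pairs because they ring. Each has $P_{xy}\le\eta$.

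Altogether, $\mathbb E\|P-P^\circ(1)\|_1\le CN/L+o(N)$. This also bounds the expected number of rings at inactive pairs. Integrating the changes of $R^{-1}$ and using (4.1), we get
$$\mathbb E\big\|R(1)^{-1}-(\Delta_t(\Gamma)+tP-tB_0)\big\|_1\le C(\xi+1/L)N+o(N).\qquad\square$$

### 4.2 Negative directions

To *trim* a graph, delete every edge that touches a vertex of degree greater than $D_0$. Changing one edge changes at most $2D_0+1$ edges of the trimmed graph. We write $\varepsilon(D_0)$ for quantities that decay faster than every power of $D_0$.

On a trimmed graph, let $T_{xy}=t^{\operatorname{dist}(x,y)}\mathbf 1[\operatorname{dist}(x,y)\le\ell]$. With $m_j=f^\top P^jf$, define
$$\Psi_{t,\ell}(f)=\sum_{j=0}^{\ell}t^jm_j-\sum_{j=\ell+1}^{2\ell}t^jm_j-\frac{t^{2\ell+1}m_{2\ell+1}}{1-t^2}+\frac{t^{2\ell+2}}{1-t^2}\sum_{j=0}^\ell\sum_v(P^jf)_v^2\,(P^{\ell+1-j}\mathbf 1)_v.$$

**Lemma 4.3.** *Fix $t$ and $\ell$, and compute $T$ and $\Delta_t$ on the trimmed version of $\Gamma$. Then*
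$$|\mathbb E f^\top T\Delta_tTf-\Psi_{t,\ell}(f)|\le\big(\varepsilon(D_0)+C\sqrt\eta\big)\|f\|_\infty^2N.$$

*Proof.* Call $x$ regular if its ball of radius $2\ell+2$ in $\Gamma$ is a tree and contains no vertex of degree greater than $D_0$. Breadth-first exploration shows that the size of this ball has bounded moments of every order. It also shows that $x$ is irregular with probability at most $\varepsilon(D_0)+C\eta$.

For regular $x$, apply (3.1) with $g=T_x$ and $h=T_y$. The factor $g_v-tg_u$ equals $-t^{\ell+1}$ when $\operatorname{dist}(x,v)=\ell+1$, and is zero otherwise. With $j=\operatorname{dist}(x,y)$, this gives
$$(T\Delta_tT)_{xy}=t^j\mathbf 1_{j\le\ell}-t^j\mathbf 1_{\ell<j\le2\ell}-\frac{t^{2\ell+1}}{1-t^2}\mathbf 1_{j=2\ell+1}+\frac{t^{2\ell+2}}{1-t^2}n_{xy}.$$
Here $n_{xy}$ counts the vertices at distance $\ell+1$ from both $x$ and $y$ that are reached from both through the same last edge.

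Multiply by $f_xf_y$ and sum. The right side becomes a weighted count of injective copies in $\Gamma$ of paths, and of tripods with legs of lengths $j,j,\ell+1-j$. By Cauchy–Schwarz, irregular $x$ contribute at most the stated error to either side. Dropping injectivity changes the expected counts by $O(\eta N)$, because a repeated vertex costs a factor $O(\eta)$. The unrestricted sum is $\Psi_{t,\ell}(f)$. $\square$

Set $\mu'=(\theta+\mu)/2$.

**Lemma 4.4.** *There are $\delta_0>0$ and a finite set $\mathcal S$ of pairs $(t,\ell)$ with $0<|t|<1/\theta$, depending only on $\rho,\theta,\mu,K$, with the following property. If $\|Pf\|\ge\mu'\|f\|$, then $\Psi_{t,\ell}(f)\le-\delta_0\|f\|^2$ for some $(t,\ell)\in\mathcal S$.*

*Proof.* Let $\nu$ be the spectral measure of $P$ at $f/\|f\|$, and let $a_j=\int(tx)^{2j}d\nu(x)$. Averaging over $\pm t$ removes the odd powers, so
$$\frac{\Psi_{t,\ell}(f)+\Psi_{-t,\ell}(f)}{2\|f\|^2}\le\Phi_{t,\ell}(\nu):=\sum_{j\le\ell/2}a_j-\sum_{\ell/2<j\le\ell}a_j+\frac K{1-t^2}\sum_{j\le\ell}(t^2\rho)^{\ell+1-j}a_j.$$
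Consider any probability measure $\nu$ on $[-\rho,\rho]$ with second moment at least $\mu'^2$. Let $x_*\ge\mu'$ be the largest absolute value in its support. Take $t=\sqrt{1+\kappa}/x_*$, with $\kappa>0$ small enough that $t<1/\theta$. Then $a_{j+1}/a_j\to1+\kappa$, and hence
$$\limsup_{\ell\to\infty}\frac{\Phi_{t,\ell}(\nu)}{a_\ell}\le-\frac1\kappa+\frac K{(1-\theta^{-2})(1-\rho/\theta^2)}.$$
This is negative for small $\kappa$. The set of such measures is weakly compact, and each $\Phi_{t,\ell}$ is continuous on it. A finite subcover, with both signs of each $t$, gives $\mathcal S$ and a uniform $\delta_0$. $\square$

### 4.3 Proof of Theorem 4.1

Let $\ell_0$ be the largest $\ell$ in $\mathcal S$. Then $\Lambda=2D_0^{\ell_0}$ bounds the absolute row sums of each $T$. Put $\zeta=\delta_0/(8\Lambda^8)$. We choose $D_0$ large and then $\eta$ small.

The algorithm trims its input. For each $(t,\ell)\in\mathcal S$, it computes $\Delta_t$ and $T$ on the trimmed graph and minimizes $\operatorname{tr}Z$ subject to
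$$\Delta_t+Z+E\succeq0,\qquad0\preceq Z\preceq KI,\qquad E\succeq0\text{ diagonal},\qquad\operatorname{tr}E\le\zeta N.$$
It returns the span, over all $(t,\ell)$, of the eigenvectors of $TZT$ with eigenvalue at least $\delta_0/32$.

Each random quantity below changes by a bounded amount when one edge changes. Thus Fact 3.1 gives exponential concentration, and the adversary's effect is negligible for small $\eta$.

*Dimension.* Trimming removes $\varepsilon(D_0)N$ edges of $\Gamma$ in expectation. By Lemma 4.2 and (H2), the matrix $\Delta_t+tB$ is within $\zeta N/4$ of a positive semidefinite matrix in $\|\cdot\|_{\infty\to1}$. By Fact 3.2, the program is feasible with $Z$ the positive part of $tB$. Hence $\operatorname{tr}(TZT)\le\Lambda^2Kr$, and $\dim\mathcal W\le Cr$.

*Correlation.* Clip the entries of $f$ at $\pm\Lambda^3$ to get $\bar f$. Then $\|f-\bar f\|^2\le KN/\Lambda^6$, so Lemma 4.4 applies to $\bar f$. For the resulting pair $(t,\ell)$, Lemma 4.3 shows that $y=T\bar f$ satisfies $y^\top\Delta_ty\le-\delta_0N/4$.

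Since $\|y\|_\infty\le\Lambda^4$, we have $y^\top Ey\le\delta_0N/8$, and so $y^\top Zy\ge\delta_0N/8$. Since $\|TZT\|\le K\Lambda^2$, it follows that $f^\top TZTf\ge\delta_0N/16$. Therefore $\|\Pi_{\mathcal W}f\|^2\ge\delta_0N/(32K\Lambda^2)$. $\square$

## 5 A correlated subspace for the hypercube

Fix $a>5$ and $b\in(4,a-1)$, and write $p(d-1)=1+\epsilon$. For large $d$ we have $\epsilon\ge b/d$. By discarding edges at random, we may assume $\epsilon\le\epsilon_0$, where the small constant $\epsilon_0$ is chosen last. The algorithm also shuffles the vertex names, so that they are independent of the edges.

Choose $M\ge2$ with $M(M+1)>(M+2/b)^2$. This is possible because $b>4$. We can then fix constants with
$$\frac{M+1}M<\rho'<\rho,\qquad\sqrt\rho<\theta<\mu<\mu'<\frac{M+1}{M+2/b}.$$
Define $p_0,p_1,p_2$ by
$$p_0(d-1)=1-M\epsilon,\qquad p_2=d^{-3},\qquad1-p=(1-p_0)(1-p_1)(1-p_2).$$
Then $1/2\le p_0d\le1-\epsilon$ and $p_1d=(1+o(1))(M+1)\epsilon$.

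Give each edge of $G$ a random subset of $\{0,1,2\}$ that contains $i$ independently with probability $p_i$, conditioned to be nonempty. This writes $G$ as the union of independent graphs $G_i\sim Q_d(p_i)$. In the analysis, we identify vertices with their true positions.

A *blob* is a component of $G_0$ whose size lies in $[\alpha\epsilon^{-2},\alpha^{-1}\epsilon^{-2}]$, for a small constant $\alpha$ fixed below. Let $N$ be the number of blobs, $\mathcal B$ their union, and $U$ the $n\times N$ vertex–blob incidence matrix. Set $\phi_S=\epsilon^2U^\top\chi_S$, so that $\|\phi_S\|_\infty\le1/\alpha$. Write $\phi_i=\phi_{\{i\}}$.

**Proposition 5.1.** *There is $c>0$ such that, from $G_0$ and $G_1$, one can compute in polynomial time a subspace $\mathcal W\subseteq\mathbb R^N$ with the following property. With probability $1-o(1)$, we have $\dim\mathcal W\le n^{1/50}$ and $\|\Pi_{\mathcal W}f\|\ge c\|f\|$ for all $f\in\operatorname{span}(\phi_1,\dots,\phi_d)$.*

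### 5.1 Subcritical estimates

Let $\tau(x,y)$ be the connection probability in $G_0$. Let $\mathcal G=\Delta_{p_0}(Q_d)^{-1}$ be the generating function of non-backtracking walks. Its eigenvalue on level $j$ is
$$\mathcal G_j=\frac{1-p_0^2}{(1-p_0)M\epsilon+2p_0j}.$$
This is always at most $1/\epsilon$, and it is $O(1)$ for $j\ge d/4$. Hence
$$\operatorname{tr}(A^2\mathcal G^m)=O(dn)\qquad(m\le4).\tag{5.1}$$
For a vertex set $Y$, define $\tau_Y$ and $\mathcal G_Y$ in the same way on $Q_d-Y$, and extend them by zero.

**Lemma 5.2.** *For every $Y$, the matrix $\mathcal G_Y-\tau_Y$ has nonnegative entries and row sums $O(1)$. If $h=\Pi_{>k}h$, then*
$$h^\top\tau_Yh\le\Big(\frac d{k+1}+O(1)\Big)\|h\|^2.$$

*Proof.* The $(x,y)$ entry of $\mathcal G_Y-\tau_Y$ has two parts. One is the weight of the non-backtracking walks that repeat a vertex. The other is $\mathbb E(X-1)_+$, where $X$ counts open paths from $x$ to $y$.

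A walk of the first kind splits into a walk, a cycle, and another walk. If $X\ge2$, then every open path has an open bypass, which forms a cycle with the bypassed segment. Choosing the initial walk, the cycle, the exit point, and the final walk bounds each row sum by
$$2\mathcal G_0^2\sum_{j\ge4}j(p_0d)^j\,\mathbb E|\lambda|^j\le\frac8{\epsilon^2}\,\mathbb E\frac{\lambda^4}{(1-p_0d|\lambda|)^2}=O\Big(\frac1{\epsilon^2d^2}\Big)=O(1).$$

Next, let $F=(1-p_0^2)I-p_0A$. This matrix is positive definite, with eigenvalue at least $j/d$ on level $j$. The matrix $(1-p_0^2)\Delta_{p_0}(Q_d-Y)$ dominates the corresponding principal submatrix of $F$. The inverse of that submatrix, extended by zero, is at most $F^{-1}$ in the semidefinite order. Hence $\mathcal G_Y\preceq F^{-1}$, and the claim follows. $\square$

Let $\tau^*=\mathbb EUU^\top$. By symmetry it has an eigenvalue $\tau_j^*$ on each level $j$, and $\tau_j^*\le\tau_0^*\le\mathcal G_0$. By Fact 3.3, components too small to be blobs contribute $O(\sqrt\alpha/\epsilon)$ to a row sum of $\tau$. The second moment of the component size is at most $\mathcal G_0^3$, so components that are too large contribute $O(\alpha/\epsilon)$. Thus $|\tau^*_j-\mathcal G_j|=O(\sqrt\alpha/\epsilon+1)$.

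We fix $\alpha$ small enough that, for small $\epsilon_0$ and large $d$,
$$p_1(d-2)\tau_1^*\ge\mu',\qquad p_1d\,\tau_0^*\le\frac{M+1}M+o(1).\tag{5.2}$$
Constants may now depend on $\alpha$.

For distinct blobs $I,J$, let $e(I,J)$ be the number of cube edges between them. Put $\tilde P_{IJ}=p_1e(I,J)$ and $\tilde P_{II}=0$. Write $N_0=\epsilon^3n$.

**Lemma 5.3.** *We have $\mathbb E\|\tilde P\|_F^2=O(N_0/d)$, $\ \mathbb E\|\tilde P\mathbf 1\|^2=O(N_0)$, and $\mathbb E\|A\mathbf 1_{\mathcal B}\|^2=O(\epsilon^2d^2n)$.*

*Proof.* Call a component large if it has at least $\alpha\epsilon^{-2}$ vertices. By Markov's inequality, $x$ lies in a large component with probability $O(\epsilon)$, so $\mathbb EN=O(N_0)$. By Markov's inequality and Fact 3.3, $x$ and $y$ lie in the same large component with probability $O(\epsilon)\,\mathcal G^2(x,y)$. Events in distinct components occur disjointly.

By the BK inequality and (5.1), the first expectation is at most $Cp_1^2\epsilon^2\operatorname{tr}(A^2\mathcal G^4)=O(\epsilon^4n/d)$.

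For the second, condition on a blob $J$. Pairs of distinct neighboring blobs contribute at most $(p_1d|J|\cdot C\epsilon)^2=O(1)$ to the conditional mean of $(\tilde P\mathbf 1)_J^2$. The remaining terms sum to $\|\tilde P\|_F^2$.

For the third, pairs of vertices in distinct blobs contribute $O(\epsilon^2d^2n)$. Pairs in one blob contribute $O(\epsilon)\operatorname{tr}(A^2\mathcal G^2)=O(\epsilon dn)$. $\square$

### 5.2 Low-rank approximation

Let $k=\lfloor\kappa\epsilon d\rfloor$ for a large constant $\kappa$. Implicit constants below do not depend on $\kappa$. Take $\epsilon_0$ small enough that $r=\sum_{j\le k}\binom dj\le n^{1/100}$. Define
$$B=p_1U^\top A\,\Pi_{\le k}U,\qquad w=\phi_\emptyset/\alpha\in[1,\alpha^{-2}]^N.$$

**Lemma 5.4.** *With probability $1-n^{-\omega(1)}$, we have $N=\Theta(N_0)$, $|\mathcal B|=O(\epsilon n)$, $0\preceq B\preceq\rho'I$, and $Bw\le\rho'w$. Moreover, every $f=\sum_iy_i\phi_i$ with $\|y\|=1$ satisfies*
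$$\|f\|^2=\Theta(N),\qquad\sum_If_I^4=O(N),\qquad f^\top Bf\ge(\mu'-o(1))\|f\|^2.$$

*Proof.* Changing one edge affects at most three blobs, each of size $O(d^2)$. By Fact 3.1 and a union bound, for all $S,S'$,
$$\frac{\chi_S^\top UU^\top\chi_{S'}}n=\tau^*_{|S|}\mathbf 1_{S=S'}\pm n^{-1/3},\qquad\frac1n\sum_{x\in\mathcal B}\chi_S(x)=\frac{\mathbb E|\mathcal B|}n\mathbf 1_{S=\emptyset}\pm n^{-1/3}.$$
The case $S=S'=\emptyset$ gives $\sum_I|I|^2=\Theta(n/\epsilon)$, and hence the bounds on $N$ and $|\mathcal B|$. The first estimate also gives $\|B\|\le p_1d(\tau_0^*+rn^{-1/3})$ and $\|f\|^2=(1+o(1))\epsilon^4n\tau_1^*$. For $|S|\le k$, it gives, entrywise,
$$B\phi_S=p_1(d-2|S|)\tau^*_{|S|}\phi_S+O(rn^{-1/3}).$$
Together with (5.2), this proves the claims about $B$. Finally, Jensen's inequality and the second estimate give
$$\sum_If_I^4\le C\epsilon^2\sum_{x\in\mathcal B}\langle y,x\rangle^4=O(\epsilon^3n).\qquad\square$$

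**Lemma 5.5.** *For every $\zeta>0$, if $\kappa$ is large enough and then $\epsilon_0$ is small enough, we have $\|\tilde P-B\|_{\infty\to1}\le\zeta N$ with probability $1-o(1)$.*

*Proof.* Each row of $\tilde P-B$ has $\ell_1$ norm at most $r\,\mathrm{poly}(d)$. By Fact 3.1, it therefore suffices to bound the expected norm by a small multiple of $N_0$. The failure event of Lemma 5.4 contributes negligibly to all expectations. The diagonal contributes $\operatorname{tr}B\le\rho r=o(N_0)$. Off the diagonal, $\tilde P-B$ equals $p_1U^\top A\Pi_{>k}U$.

*Decoupling.* Mark each vertex red with probability $\epsilon^2$. Independently, draw $\lceil\epsilon^2n\rceil$ uniform blue vertices with replacement. Let $\mathcal I$ be the set of blobs with a red vertex. Let $\mathcal J$ be the set of blobs with a blue vertex and no red vertex.

Given $G_0$, for $I\ne J$ we have $\Pr[I\in\mathcal I,J\in\mathcal J]=\pi_I\pi'_J$, and both factors are bounded below by a constant. Dividing the two test vectors by these factors bounds the expected off-diagonal norm by
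$$C\,\mathbb E\max_{g\in\{\pm1\}^{\mathcal I}}\sum_{J\in\mathcal J}|\xi_J(g)|,\qquad\xi_J(g)=p_1\langle\mathbf 1_J,h_g\rangle,\qquad h_g=\Pi_{>k}A\sum_{I\in\mathcal I}g_I\mathbf 1_I.$$
For all $g$, we have $\sum_J\xi_J(g)^2\le\Xi:=2\|\tilde P\mathbf 1\|^2+2\|B\|^2N$, and $\mathbb E\Xi=O(N_0)$. Fix a small $\beta>0$, and let $\nu(g)$ count the $J\in\mathcal J$ with $|\xi_J(g)|>\beta$. Then
$$\sum_J|\xi_J(g)|\le\beta N+\sqrt{\Xi\,\nu(g)}.$$
By Cauchy–Schwarz, it remains to make $\mathbb E\max_g\nu(g)/N_0$ arbitrarily small.

*Exploration.* Reveal the components of all red vertices. This determines $\mathcal I$ and every $h_g$. By Lemmas 5.3 and 5.4, except with probability $O(\kappa^{-1/2})$ we have
$$|\mathcal I|\le CN_0,\qquad\max_g\|h_g\|^2\le\sqrt\kappa\,\epsilon^2d^2n.$$
Condition on such an outcome, and fix $g$. Reveal the blue vertices and their components one at a time. If $Y$ is the set explored so far, then the rest of $G_0$ is percolation on $Q_d-Y$. By Markov's inequality and Lemma 5.2, the next blue vertex finds a new blob with $|\xi_J(g)|>\beta$ with conditional probability at most
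$$\frac1{\alpha\epsilon^2n}\cdot\frac{p_1^2\,h_g^\top\tau_Yh_g}{\beta^2}\le\frac{C\epsilon}{\beta^2\sqrt\kappa}.$$
So $\nu(g)$ is dominated by a binomial variable of mean $CN_0/(\beta^2\sqrt\kappa)$. For any fixed $\beta'>0$,
$$\Pr[\nu(g)\ge\beta'N_0]\le\Big(\frac C{\beta'\beta^2\sqrt\kappa}\Big)^{\beta'N_0}.$$
For large $\kappa$, this survives a union bound over the $2^{CN_0}$ choices of $g$. On the exceptional events, use $\nu(g)\le N=O(N_0)$. $\square$

### 5.3 Proof of Proposition 5.1

Join two blobs if $G_1$ has an edge between them. Given $G_0$, these edges are independent, with probabilities
$$1-(1-p_1)^{e(I,J)}\in[\tilde P_{IJ}-\tilde P_{IJ}^2,\ \tilde P_{IJ}].$$
Choose $K$ to cover the constants in Lemma 5.4 and the range of $w$. Take $\eta,\delta$ from Theorem 4.1, and apply Lemma 5.5 with $\zeta\ll\eta$.

Call a blob $I$ heavy if $(\tilde Pw)_I>\rho w_I$. Obtain $P$ from the edge probabilities by zeroing all entries greater than $\eta$, and all rows and columns of heavy blobs. Then (H1) holds.

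The entries greater than $\eta$ have total mass at most $\|\tilde P\|_F^2/\eta$, which is $o(N)$ with probability $1-o(1)$. For heavy $I$,
$$((\tilde P-B)w)_I\ge(1-\rho'/\rho)(\tilde P\mathbf 1)_I,$$
so the heavy rows have total mass $O(\zeta N)$. Hence $\|P-\tilde P\|_1=O(\zeta N)$, and (H2) holds with $B_0=0$. The blob graph can also be coupled to a sample from $P$ so that, with probability $1-o(1)$, they differ in at most $\eta N$ edges.

Let $f$ be as in Lemma 5.4. Clipping it at $\pm L$, and using its fourth moment and $\|P-B\|\le2\rho$, gives
$$|f^\top(P-B)f|\le C(L^2\zeta+1/L)N.$$
Thus $f^\top Pf\ge\mu\|f\|^2$ when $\zeta$ is small. Apply Theorem 4.1 to each direction in a $\sqrt\delta/2$-net of the unit sphere of $\operatorname{span}(\phi_i)$. The net has $e^{O(d)}$ points, and $N\ge n/\mathrm{poly}(d)$. A union bound proves the proposition with $c=\sqrt\delta/2$. $\square$

## 6 Coordinate recovery

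We now use the independent graph $G_2$ to separate the coordinates within $\mathcal W$.

### 6.1 Estimating moments of the first Fourier level

**Lemma 6.1.** *There is a linear operator $\mathcal L$ with the following two properties for $m\in\{2,4\}$.*

1. *For every mean-zero $F$, we have $\|\mathcal LF-\Pi_{=1}F\|_{L^m}\le d^{-\omega(1)}\|F\|_{L^m}$.*
2. *Given the renamed graph $G_2$ and functions $F_1,\dots,F_m$ independent of it, one can compute in time $n^{1+o(1)}$ an unbiased estimate of $\mathbb E_x\prod_j\mathcal LF_j(x)$ with variance at most $n^{-1+o(1)}\prod_j\|F_j\|_\infty^2$.*

*Proof.* Let $T=d\log^2d$. The operator $e^{2T/d}e^{-T(I-A/d)}$ multiplies level $j$ by $e^{-2(j-1)\log^2d}$. By Bonami's inequality, it has the first property. We approximate it by a polynomial in $A/d$ of degree $O(s)$, where $s=\lceil d^{3/4}\rceil$.

The map $y(u)=s\sqrt{(1+u)/(1-u)}$ sends the unit disc into the sector $|\arg y|<\pi/4$. Expand
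$$e^{-y(u)(1-x)}=\sum_{j\ge0}\Phi_j(x)u^j.$$
By Fact 3.4 and Cauchy's formula, each $\Phi_j(A/d)$ is a contraction on $L^2$ and $L^4$. The solution of $y(u_0)=T$ satisfies $1-u_0=\Theta(d^{-1/2}\log^{-4}d)$. Hence the function $\Phi=\sum_{j\le s}u_0^j\Phi_j$ gives an operator $\Phi(A/d)$ within $e^{-d^{1/5}}$ of $e^{-T(I-A/d)}$ in both operator norms.

Cauchy's formula on $|u|=1/2$ shows that $|\Phi(x)|\le e^{O(s)}$ for complex $|x|\le2$. Its $i$-th Taylor coefficient is therefore at most $2^{-i}e^{O(s)}$. Truncate at degree $O(s)$, which costs at most $e^{-s}$ in operator norm, and multiply by $e^{2T/d}$. This gives
$$\mathcal L=\sum_{i\le O(s)}q_i(A/d)^i,\qquad\sum_i|q_i|\le e^{O(s)},$$
and $\mathcal L$ has the first property.

Now $\prod_j\mathcal LF_j(x)$ is a weighted sum over $m$-tuples of walks from $x$. The weight depends only on the lengths of the walks and the values of the $F_j$ at their endpoints. Keep the tuples that lie in $G_2$, and divide the weight of each by $p_2^e$, where $e$ is its number of distinct edges. The result is unbiased and is at most $e^{O(s\log d)}\prod_j\|F_j\|_\infty$ in absolute value. It is independent of the corresponding estimate at all but $d^{O(s)}=n^{o(1)}$ other vertices. Averaging over $x$ proves the second property. $\square$

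### 6.2 Proof of Theorem 1.2(a)

Here $c$ denotes positive constants that may change from line to line. We maintain vectors $f_1,\dots,f_m\in\mathbb R^N$ such that
$$\Big\|\sum_jy_jf_j\Big\|^2\le N\|y\|^2\quad\text{for all }y,\qquad\sigma_d(H)\ge c.\tag{6.1}$$
Here $H$ is the unknown $d\times m$ matrix $H_{ij}=\langle\phi_i,f_j\rangle/N$, and $\sigma_d$ is its $d$-th singular value. By Proposition 5.1, an orthonormal basis of $\mathcal W$ scaled by $\sqrt N$ satisfies (6.1), with $m\le n^{1/50}$. Lemma 5.4 gives $\|H\|=O(1)$.

To *flatten* the vectors, set all of them to zero on the blobs where $\sum_jf_j(I)^2>d^2m$. There are at most $N/d^2$ such blobs, so each row of $H$ changes by $O(1/d)$ in norm. Thus (6.1) is preserved.

Let $F_j$ be the function $(\epsilon^2n/N)Uf_j$ minus its mean. The algorithm can compute it, and $\Pi_{=1}F_j(x)=(H^\top x)_j$. After flattening,
$$\|F_j\|_\infty=O(d^2\sqrt m),\qquad\Big\|\sum_jy_jF_j\Big\|_{L^2}=O(\sqrt d)\,\|y\|.$$

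*Reducing the dimension.* Flatten, and use Lemma 6.1 to estimate the second-moment matrix $H^\top H$. The bias is $d^{-\omega(1)}$ in operator norm. The sampling error has expected squared Frobenius norm at most $m^4n^{-1+o(1)}=o(1)$. Replace the $f_j$ by the $d$ combinations given by the top eigenvectors of the symmetrized estimate. Then (6.1) holds with $m=d$.

These new vectors depend on $G_2$, so the next step needs fresh edges. We therefore split $G_2$ at the outset into two independent samples of equal density $\Theta(d^{-3})$, and use one for each step. Lemma 6.1 holds unchanged for both.

*Separating the coordinates.* Flatten again. Lemma 6.1 now gives all second and fourth moments of $H^\top x$ to within $d^{-\omega(1)}$, with probability $1-o(1)$. Let $\Sigma=H^\top H$. The rows $o_1,\dots,o_d$ of $H\Sigma^{-1/2}$ are orthonormal. For $X=\Sigma^{-1/2}H^\top x=\sum_ix_io_i$ and any $y\in\mathbb R^d$,
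$$\mathbb E_x\big[\langle y,X\rangle^2XX^\top\big]=\|y\|^2I+2yy^\top-2\sum_i\langle y,o_i\rangle^2o_io_i^\top.$$
Choose $y$ standard Gaussian. With probability $1-o(1)$, the numbers $\langle y,o_i\rangle^2$ are $d^{-6}$-separated. Diagonalizing our estimate of the last sum therefore recovers the $o_i$ to within $d^{-\omega(1)}$, up to order and signs. This ambiguity is a cube automorphism, so we ignore it.

*Rounding.* Using these estimates, form $f^{(i)}=\sum_j(o_i)_jf_j$. Then $\|f^{(i)}\|^2\le N$ and
$$\langle\phi_i,f^{(i)}\rangle/N=o_i^\top\Sigma^{1/2}o_i-o(1)\ge c.$$
Clipping $f^{(i)}$ at $\pm L$ changes the left side by at most $1/(\alpha L)$. Clip at a large constant $L$ and divide by $L$. For each vertex $v$ in a blob $I$, let $\hat z(v)_i$ be an independent sign whose mean is the resulting value at $I$. Assign the other vertices arbitrarily.

By Hoeffding's inequality, with probability $1-o(1)$, every $i$ satisfies
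$$\sum_{v\in\mathcal B}\hat z(v)_iz(v)_i\ge cN/\epsilon^2\ge c\,\epsilon n.$$
Sum over $i$. Since $|\mathcal B|=O(\epsilon n)$, at least $c\epsilon n$ vertices satisfy $\langle\hat z(v),z(v)\rangle\ge cd$. Finally, $\epsilon\ge c\min\{pd-1,1\}$ for the original value of $p$. $\square$

## 7 Information-theoretic lower bound

We now prove Theorem 1.2(b). Choose $b\in(0,4)$ with $p(d-1)\le1+b/d$, and fix $\delta,\zeta>0$. We show that
$$\mathbb E\,\mathrm{Loc}_\delta(\hat z)\le(2\zeta+o(1))\,n/d.$$
Let $R=Td$ for a large constant integer $T$.

### 7.1 An idealized neighborhood

Grow a tree $\mathcal T$ together with positions $\varphi:\mathcal T\to\{\pm1\}^d$. The root $o$ has a uniform position. Each node of depth less than $2R$ has a child in each direction independently with probability $p$, except for the direction leading to its parent. Order the children of each node at random. Given the ordered tree, the directions at each node are distinct and otherwise uniform.

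Let $\partial$ be the set of nodes at depth $R$ that have a descendant at depth $2R$. Let $\mathcal T_0$ be $\mathcal T$ without the strict descendants of $\partial$. The *skeleton* consists of $o$ and the paths from $o$ to $\partial$. Let $\mathcal C$ be the set of pairs of distinct nodes with equal positions.

For a large constant $\Lambda$, call $\mathcal T$ *typical* if
$$|\partial|\le\delta^2e^{4T}/32,\qquad|\mathcal T|\le\Lambda d^2,\qquad\text{all degrees are at most }\log d.$$
Put $m=d^{1/5}$. Call $\varphi$ *spread* if each direction occurs at most $m$ times on the skeleton, and each Hamming ball of radius $2$ contains at most $m$ points of $\varphi(\mathcal T_0)$.

**Lemma 7.1.** *For suitable $T$ and $\Lambda$, with probability at least $1-(2\zeta+o(1))/d$, the tree is typical, $\varphi$ is spread, and $|\mathcal C|\le\sqrt d$.*

*Proof.* Consider the branching process with binomial offspring of mean $1+4/d$. Its probabilities $q_j$ of surviving $j$ generations satisfy $q_{j+1}\le(1+4/d)q_j-cq_j^2$, so $q_d=O(1/d)$. By comparison, $\mathbb E|\partial|\le Ce^{bT}/d$ for an absolute constant $C$. Since $b<4$, the bound on $|\partial|$ fails with probability at most $\zeta/d$ when $T$ is large.

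Constants may now depend on $T$. Since $\mathbb E|\mathcal T|=O(d)$, the size bound fails with probability at most $\zeta/d$ for large $\Lambda$. The degree bound fails with probability $d^{-\omega(1)}$.

Given $\mathcal T$, each tree path is embedded as a non-backtracking walk of length at most $4R$. Its law is bounded by a constant times that of simple random walk. Two nodes at tree distance at least $20$ are therefore within Hamming distance $4$ with probability $O(d^4\,\mathbb E\lambda^{20})=O(d^{-6})$. In a typical tree, no such pair exists except with probability $O(d^{-2})$. Each ball of radius $2$ then contains the positions of at most $(\log d)^{20}\le m$ nodes. The skeleton has $O(d)$ edges, so the bound on its directions fails with probability $d^{-\omega(1)}$.

Finally, the expected number of pairs at tree distance $j$ is $O(dj)$. Hence
$$\mathbb E|\mathcal C|\le Cd\sum_{j=4}^{4R}j\,\mathbb E|\lambda|^j=O(1/d),$$
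and Markov's inequality finishes the proof. $\square$

### 7.2 The information in the vacant sites

**Lemma 7.2.** *Fix a typical $\mathcal T$ and a set $J_0\subseteq\mathcal T_0$. Let $\omega\sim Q_d(p)$ be independent of $\varphi$, and obtain $\omega'$ by deleting all its edges that touch $\varphi(J_0)$. For every possibly randomized guess $y=y(\varphi|_\partial,\omega')\in\{\pm1\}^d$,*
$$\Pr[\varphi\text{ is spread and }\langle y,\varphi(o)\rangle\ge\delta d]\le e^{-\delta^2d/16+o(d)}.$$

*Proof.* We first change the law of $\varphi$ on $\mathcal T_0$. Give the skeleton edges independent uniform directions. Then add the remaining nodes one at a time, each in a uniform direction not yet used at its parent. The original law is this law conditioned on the skeleton directions being distinct at every node. That event has probability $\Omega(1)$, so it suffices to treat the new law.

Cut the skeleton at its root and branch points into $O(1)$ segments. Let $\mathcal F$ record $\varphi(o)$ and the multiset of directions on each segment. Then $\mathcal F$ determines $\varphi|_\partial$.

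*Without the vacancies.* Suppose that the guess uses $\omega$ in place of $\omega'$. Then $\omega$ is independent randomness. Replace each segment length by an independent Poisson variable with that mean. The original lengths occur with probability $d^{-O(1)}$.

The coordinates are now independent broadcast processes, with correlation $e^{-2T}$ between the root and each node of $\partial$. Let $u_i=\mathbb E[\varphi(o)_i\mid\varphi|_\partial]$. These variables are independent, and Fact 3.5 gives $\mathbb E|u_i|\le\delta/4$. By Hoeffding's inequality, each of the events
$$\sum_i|u_i|\ge\delta d/2,\qquad\langle y,\varphi(o)-u\rangle\ge\delta d/2$$
has probability at most $e^{-\delta^2d/8}$. With the original lengths, the guess therefore succeeds with probability at most $d^{O(1)}e^{-\delta^2d/8}$.

*Change of measure.* Let $E_\varphi$ be the set of cube edges touching $\varphi(J_0)$. Given $\varphi$, the density of $\omega'$ with respect to $Q_d(p)$ is
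$$L_\varphi=(1-p)^{-|E_\varphi|}\mathbf 1[E_\varphi\text{ is closed}].$$
Put $\bar L=\mathbb E[\mathbf 1_{\text{spread}}L_\varphi\mid\mathcal F,\omega]$. By Cauchy–Schwarz, it suffices to prove that
$$\mathbb E\bar L^2=\mathbb E\big[\mathbf 1_{\varphi,\varphi'\text{ spread}}\,(1-p)^{-|E_\varphi\cap E_{\varphi'}|}\big]\le e^{o(d)},\tag{7.1}$$
where $\varphi$ and $\varphi'$ are conditionally independent copies given $\mathcal F$.

Fix a spread $\varphi$ and let $S=\varphi(\mathcal T_0)$. Define $h=2$ on $S$, $h=d^{-1/2}$ at distance one from $S$, and $h=0$ elsewhere. We have $(1-p)^{-1}\le e^{2/d}$, and every vertex has at most $m$ neighbors in $S$. So the integrand of (7.1) is at most $e^{H_0+H_1}$, where $H_0$ and $H_1$ are the sums of $h\circ\varphi'$ on and off the skeleton.

*Off the skeleton.* A new child of a node at $x$ is uniform among at least $d/2$ neighbors of $x$. If $x\notin S$, then at most $2m$ of these lie within distance one of $S$. The conditional mean of $e^{2h}$ at the child is therefore
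$$\begin{cases}1+O(d^{-1/2})&\text{if }h(x)=2,\\1+O(m/d)&\text{if }h(x)=d^{-1/2},\\1+O(md^{-3/2})&\text{if }h(x)=0.\end{cases}$$
In every case it is at most $\exp(h(x)/\log d+Cd^{-1.3})$. There are $O(d^2)$ nodes, each with at most $\log d$ children. The associated supermartingale gives
$$\mathbb E\big[e^{2H_1-(H_0+H_1)}\mid\varphi'\text{ on the skeleton}\big]\le e^{O(d^{0.7})}.$$
Hence $\mathbb Ee^{H_0+H_1}\le e^{O(d^{0.7})}\,\mathbb Ee^{2H_0}$.

*On the skeleton.* We have $H_0\le2Y+O(\sqrt d)$, where $Y$ counts the skeleton nodes that $\varphi'$ places in $S$. Given $\mathcal F$, the directions on each segment come in uniformly random order. When $j$ steps of a segment remain, the next node lies in $S$ with probability at most $m^2/j$. Indeed, at most $m$ directions lead into $S$, and each occurs at most $m$ times. Thus
$$\mathbb Ee^{4Y}\le e^4\prod_{j\le R}(1+e^4m^2/j)^{O(1)}=e^{O(d^{0.4}\log d)},$$
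which proves (7.1). $\square$

### 7.3 Proof of Theorem 1.2(b)

*Coupling the tree with the cube.* We build a graph $G^*$ by visiting $\mathcal T$ in breadth-first order. At the start, only the root is *retained*. At a retained node $u$ of depth less than $2R$, declare each undecided cube edge at $\varphi(u)$ open exactly when $u$ has a child in that direction. Retain such a child if no retained node already has its position.

Let $J$ be the set of retained nodes of depth less than $2R$. Copy all edges not touching $\varphi(J)$ from an independent $\omega\sim Q_d(p)$. Every edge is decided by a fresh coin. Hence $G^*\sim Q_d(p)$, independently of $\varphi(o)$. The pair $(\mathcal T,\mathcal C)$ determines the retained nodes, the set $J$, and the open edges touching $J$ as an abstract graph.

*An observer.* Put $J_0=J\cap\mathcal T_0$. Give an observer $\mathcal T$, $\mathcal C$, the positions of $\partial$ and its descendants, and the graph $\omega'$ of Lemma 7.2. The observer can also delete the edges touching $\varphi(J\setminus J_0)$.

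It then places $J$ on arbitrary distinct isolated sites, avoiding the retained nodes of depth $2R$, and draws the known edges. Enough sites exist because those of $\varphi(J)$ qualify. The resulting graph $G'$ is the image of $G^*$ under a permutation $\pi$ that moves at most $2|J|$ sites. The observer knows $\pi(\varphi(o))$.

The observer renames $G'$ by a uniform bijection $\sigma$ and runs the estimator. The bijection $\sigma\pi$ is uniform and independent of $(G^*,\varphi(o))$. So the estimator receives a correctly distributed instance, with hidden map $z=(\sigma\pi)^{-1}$. The known vertex $v=\sigma\pi(\varphi(o))$ is uniform and independent of this instance.

*Choosing the automorphism.* Let $s(g)$ be the count in the definition of $\mathrm{Loc}_\delta$. Draw $g$ with probability proportional to $e^{s(g)/\sqrt n}$. The mean of $s(g)$ is at least $\max s-\sqrt n\log(2^dd!)$. Therefore
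$$\mathbb E\,\mathrm{Loc}_\delta(\hat z)\le n\Pr[\langle g\hat z(v),\varphi(o)\rangle\ge\delta d]+o(n/d).\tag{7.2}$$
The observer can compute every $s(g)$ to within $2|J|$ by using $\sigma^{-1}$ in place of $z$. For typical $\mathcal T$, it can thus sample $g$ to within total variation distance $O(d^2/\sqrt n)$. It guesses $y=g\hat z(v)$.

*Removing the side information.* Fix a typical $\mathcal T$. Enumerate the possible sets $\mathcal C$ of size at most $\sqrt d$, and the possible directions of the edges entering $\partial$. There are $e^{O(\sqrt d\log d)}$ choices.

Each choice fixes $J_0$. It also allows the positions of the descendants of $\partial$ to be simulated from $\varphi|_\partial$, with the correct conditional law whenever the chosen directions are correct. So each choice turns the observer into a guess of the form allowed in Lemma 7.2, defined arbitrarily on inconsistent inputs.

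By a union bound and Lemma 7.1, the probability in (7.2) is at most
$$\frac{2\zeta+o(1)}d+e^{O(\sqrt d\log d)}\,e^{-\delta^2d/16+o(d)}=\frac{2\zeta+o(1)}d.$$
Since $\zeta$ was arbitrary, the theorem follows. $\square$
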